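\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\D{\mathrm D}
\newcommand\V{\mathrm V}
\newcommand\cX{\mathcal X}
\newcommand\cS{\mathcal S}
\newcommand\cQ{\mathcal Q}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\Var{\operatorname{Var}}

\begin{document}
\title{Critical Ising model on Poisson--Delaunay and Poisson--Voronoi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nearest-neighbor Ising model with equal couplings on the Delaunay triangulation of a planar Poisson process and on the dual Voronoi graph. We prove that on both graphs the phase transition is continuous and sharp, that the two critical points are Kramers--Wannier dual, and that the critical random cluster measures satisfy RSW-type estimates with arbitrary boundary conditions.

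No positive association is available after averaging over the graph. Our substitute is a bound on the squared influences of edges, valid on all planar graphs, which we obtain from the area of a one-parameter family of s-embeddings. It is combined with an RSW argument based on rotation invariance.
\end{abstract}
\maketitle

\section{Introduction, main results and perspectives}

\subsection{General context}
Let $\eta$ be a Poisson process of unit intensity in the plane. We write $G^\D$ for its Delaunay triangulation and $G^\V$ for the dual graph, formed by the vertices and edges of the Voronoi cells. These graphs were proposed by Christ, Friedberg and Lee~\cite{CFL} as isotropic lattices for field theory, and they are the standard model of quenched topological disorder. Simulations of the Ising model on $G^\D$ go back to~\cite{EGRW,JKV} and indicate a continuous transition with Onsager's exponents; see~\cite{BV} for a more recent discussion. To our knowledge, it has remained open even whether the magnetization vanishes at the critical point.

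The available methods do not cover this setting. The proof of continuity in~\cite{ADS} uses reflection positivity. Crossing estimates derived from fermionic observables~\cite{Che,Mah,CW} need an s-embedding with controlled geometry. Explicit ones exist when the couplings are tuned to the angles of a circle pattern~\cite{Lis}, but none is known for equal couplings. Results on random couplings, such as~\cite{Mah2,OAI}, concern weak disorder, whereas our model has no small parameter. Finally, the general RSW theorems~\cite{BR,Tas,DT,KT} require a measure that is both symmetric and positively associated. Here the quenched measure has no symmetry. The annealed one is not known to be positively associated, since adding a point to $\eta$ both creates and destroys edges.

\subsection{Main results}
Let $\P,\E$ refer to $\eta$, and let $\Lambda_r:=[-r,r]^2$. For $\tau\in\{\D,\V\}$, consider the Ising model on the vertices of $G^\tau$ with all couplings equal to $\beta$. Let $\phi^1_\beta$ be the corresponding wired random cluster (FK) measure, with $q=2$ and edge parameter $1-e^{-2\beta}$. Recall that $\langle\sigma_v\rangle^+_\beta=\phi^1_\beta[v\leftrightarrow\infty]$. Connections between subsets of the plane are realized by open curves; see Section~\ref{sub:graphs}.

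\begin{theorem}\label{thm:main}
For each $\tau\in\{\D,\V\}$ there is $\beta_c^\tau\in(0,\infty)$ such that the following holds, with constants $c,C>0$ depending on $\beta$.
\begin{enumerate}
\item[(i)] If $\beta<\beta_c^\tau$, then $\E\phi^1_\beta[\Lambda_1\leftrightarrow\partial\Lambda_n]\le Ce^{-cn}$.
\item[(ii)] If $\beta=\beta_c^\tau$, then $\E\phi^1_\beta[\Lambda_1\leftrightarrow\partial\Lambda_n]\le Cn^{-c}$. In particular, almost surely $\langle\sigma_v\rangle^+_\beta=0$ for all $v$, and the Gibbs measure is unique.
\item[(iii)] If $\beta>\beta_c^\tau$, then almost surely $\langle\sigma_v\rangle^+_\beta>0$ for all $v$.
\end{enumerate}
Moreover, $\sinh(2\beta_c^\D)\sinh(2\beta_c^\V)=1$.
\end{theorem}

\begin{theorem}\label{thm:RSW}
Let $\beta=\beta_c^\tau$. For each $\varepsilon>0$ there are $c,L_0>0$ such that, for each $L\ge L_0$, the following holds with $\P$-probability at least $1-\varepsilon$. Given any states of the edges that do not meet the annulus $\Lambda_{3L}\smallsetminus\Lambda_L$, this annulus contains an open circuit around $\Lambda_L$ with probability at least $c$, and the same is true for a dual-open circuit.
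\end{theorem}

Both results rest on a deterministic inequality. Its constant does not depend on the size or on the degrees of the graph.

\begin{theorem}\label{thm:infl}
Let $G$ be a finite connected planar graph with couplings $J_e\in[J_0,J_0^{-1}]$, where $J_0>0$. Let $u\ne w$ lie on a common face, and let $p:=\langle\sigma_u\sigma_w\rangle$. Then
\[
\sum_e\Big(\frac{\partial p}{\partial J_e}\Big)^2\ \le\ C(J_0)\,p^2(1-p)^2\log\frac{\mathrm e}{p(1-p)}.
\]
\end{theorem}

\subsection{Further perspectives}
We prove neither conformal invariance nor the values of the critical exponents. A natural next step is to show that critical crossing probabilities become deterministic at large scales. Proposition~\ref{prop:var} only bounds their fluctuations.

\subsection{Organization of the paper}
Section~\ref{sec:def} fixes the notation and collects correlation inequalities. Theorem~\ref{thm:infl} is proved in Section~\ref{sec:area}. In Section~\ref{sec:var} we use it to control the dependence of crossing probabilities on $\eta$. Section~\ref{sec:RSW} contains the RSW argument and the proofs of Theorems~\ref{thm:main} and~\ref{thm:RSW}. Two lemmas of plane geometry are proved in the appendix.

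\section{Definitions and preliminaries}\label{sec:def}

We freely use the FKG inequality, the domain Markov property, the comparison of boundary conditions and planar duality; see~\cite{Gri}. The model dual to $(\tau,\beta)$ is $(\tau^*,\beta^*)$, where $\tau^*$ is the other type and $\sinh(2\beta)\sinh(2\beta^*)=1$. Starred quantities refer to this model.

\subsection{Graphs in convex domains}\label{sub:graphs}
In both models we index the edges by Voronoi edges. An \emph{open curve} of type $\V$ is a curve contained in the union of open edges. An open curve of type $\D$ is a curve that avoids the Voronoi vertices and the closed edges. Open and dual-open curves cannot cross.

For a convex polygon $\Omega$, the edges of the graph $G_\Omega$ are the Voronoi edges that meet $\Omega$. For type $\D$, its vertices are the cells that meet $\Omega$. For type $\V$, they are the endpoints of the segments $e\cap\Omega$. A set $A\subset\partial\Omega$ defines a \emph{terminal}: the set of cells meeting $A$, respectively of endpoints lying on $A$. A \emph{quad} $\cQ=(\Omega;A,B)$ is a convex polygon with two disjoint closed boundary arcs. We write $\cQ^\perp$ for the same polygon with the two complementary arcs.

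\subsection{Effective couplings}
For a finite graph $H$ with terminals $A,B$, set
\[
\kappa(H;A,B):=-\log\phi_H^{A\cup B}[A\not\leftrightarrow B]\in[0,\infty],
\]
where $A\cup B$ is wired together. If $A$ and $B$ are contracted separately, then $\langle\sigma_A\sigma_B\rangle=\tanh(\kappa/2)$. For a quad, $\kappa(\cQ):=\kappa(G_\Omega;A,B)$. The following facts are standard.
\begin{itemize}
\item[(P1)] Adding edges, identifying vertices or enlarging terminals does not decrease $\kappa$. If several graphs are glued along their two terminals only, their values of $\kappa$ add.
\item[(P2)] Suppose $H$ is part of a larger graph and is attached to the rest, by edges or wirings, only through $A\cup B$. Then, given any states of the other edges, $A\not\leftrightarrow B$ in $H$ with probability at least $e^{-\kappa(H;A,B)}$.
\item[(P3)] If $H$ is a subgraph of a graph in which $A$ is wired and $B$ is wired, then $A\leftrightarrow B$ in $H$ with probability at least $\tanh(\kappa/2)\ge1-2e^{-\kappa}$.
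\item[(P4)] For each quad, $e^{-\kappa(\cQ^\perp)}=\tanh(\kappa^*(\cQ)/2)$.
\end{itemize}

We also need the inequality of Ding, Song and Sun~\cite[Theorem~1.1]{DSS}. For a ferromagnetic Ising model on a finite graph, a vertex $o$, an arbitrary external field $g$ and a field $h\ge0$, it states that
\begin{equation}\label{eq:DSS}
\langle\sigma_o\rangle_{g+h}-\langle\sigma_o\rangle_{g-h}\le\langle\sigma_o\rangle_h-\langle\sigma_o\rangle_{-h}.
\end{equation}

\begin{lemma}\label{lem:sub}
One has $\kappa(H;\bigcup_iA_i,B)\le2\sum_i\kappa(H;A_i,B)$.
\end{lemma}
\begin{proof}
We may assume that no $A_i$ meets $B$. Contract $B$ to a vertex $o$, and let $\lambda(f):=\operatorname{artanh}\langle\sigma_o\rangle_f$ for fields $f$ vanishing at $o$. Adding the field $-\frac12(\lambda(g+h)+\lambda(g-h))$ at $o$ to $g$ turns \eqref{eq:DSS} into $\lambda(g+h)-\lambda(g-h)\le2\lambda(h)$. Take $h=t\mathbf 1_{A'}$ and $g=t\mathbf 1_A+h$, and let $t\to\infty$. This gives $\kappa(H;A\cup A',B)\le\kappa(H;A,B)+2\kappa(H;A',B)$. Now use induction.
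\end{proof}

\begin{lemma}\label{lem:two}
Let $R$ be a square with a marked pair of opposite sides. Under any boundary conditions, the probability that two distinct open clusters of $G_R$ join these sides is at most $2e^{-\kappa(R^\perp)}$.
\end{lemma}
\begin{proof}
Call the marked sides left and right. Condition on the highest open crossing $\pi$ and the edges above it, and on the lowest one $\pi'$ and the edges below it. We may assume that $\pi$ and $\pi'$ are disjoint. The graph between them, with terminals $\pi$ and $\pi'$, is obtained from that of $R^\perp$ by enlarging the terminals. By (P1) and (P3), $\pi\not\leftrightarrow\pi'$ with conditional probability at most $2e^{-\kappa(R^\perp)}$.
\end{proof}

\subsection{Annuli}\label{sub:ann}
Let $\alpha(x,r)$ be the value of $\kappa$ for $G_{x+\Lambda_{3r}}$ with the following two terminals. The first is the whole boundary. The second consists of the cells (type $\D$), or the endpoints of the edges (type $\V$), that meet $x+\Lambda_r$.

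Call the closed annulus between the two squares \emph{regular} if each of its points lies within $r/10$ of $\eta$. Let $E$ be the quad $[0,6]\times[0,1]$ with the two long sides as arcs. Lemma~\ref{lem:sub}, applied to the four outer sides, and (P2) show that for a regular annulus
\begin{equation}\label{eq:ann}
\alpha(x,r)\le2\textstyle\sum_{i=1}^4\kappa(E^{(i)}),
\end{equation}
where $E^{(i)}\subset x+\Lambda_{3r}$ are the copies of $rE$ adjacent to these sides.

Put $\xi(x,r):=1-e^{-\alpha(x,r)}$ if the annulus is regular, and $\xi(x,r):=1$ otherwise. This variable depends only on the points of $\eta$ in $x+(\Lambda_{4r}\smallsetminus\Lambda_{r/2})$. If these sets are disjoint for several annuli, the variables $\xi$ are independent. By (P2), under any FK measure all these annuli are crossed by open curves with probability at most $\prod\xi$.

\section{Influences of edges and the area of s-embeddings}\label{sec:area}

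In this section we prove Theorem~\ref{thm:infl}. It is enough to show that
\begin{equation}\label{eq:small}
\textstyle\sum_e(\partial p/\partial J_e)^2\le Cp^2\log(\mathrm e/p).
\end{equation}
Indeed, for $p\ge\frac12$ one applies \eqref{eq:small} to the dual two-terminal graph, whose correlation is $(1-p)/(1+p)$.

Edges that lie on no simple path from $u$ to $w$ do not affect $p$, and we delete them. For the remaining edges $\partial p/\partial J_e>0$. Add an edge $e_0=uw$ with $J_{e_0}=0$ inside the common face, and let $v_\pm$ be the two faces adjacent to it. The new graph is 2-connected. Each edge spans a \emph{tile}, the quadrilateral formed by its two endpoints and its two faces. The tiles of the edges $e\ne e_0$ form a closed disc with boundary $uv_+wv_-$.

\subsection{Fermionic observables}
We use the following facts from~\cite[Sections~2.1, 2.2 and~2.4]{Che}. The sides $c=(x,v)$ of tiles, where $x$ is a vertex and $v$ is a face, are called corners. The Kadanoff--Ceva observables
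\[
X(x,v):=\langle\mu_v\mu_{v_+}\sigma_x\sigma_u\rangle,\qquad Y(x,v):=\langle\mu_v\mu_{v_+}\sigma_x\sigma_w\rangle
\]
are real spinors on corners. The first branches around all vertices, faces and tiles except $u,v_+$, and the second around all except $w,v_+$. In particular, inside the disc they are defined on the same double cover.

Let $v_0x_0v_1x_1$ be the tile of $e$, listed counterclockwise. Write $X_{ij}:=X(x_j,v_i)$, with the lifts of the corners $11,01,00,10$ chosen consecutively. Define $\theta=\theta_e\in(0,\frac\pi2]$ by $\cos\theta=\tanh 2J_e$. Both observables satisfy the propagation equation
\begin{equation}\label{eq:prop}
X_{01}=X_{00}\cos\theta+X_{11}\sin\theta,\qquad X_{10}=X_{00}\sin\theta-X_{11}\cos\theta.
\end{equation}
This transformation is orthogonal. Hence there are functions $a,b,k$ on the vertices and faces of the disc, vanishing at $v_+$, such that at each corner
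\[
a(x)-a(v)=X^2,\qquad b(x)-b(v)=Y^2,\qquad k(x)-k(v)=XY.
\]
The functions $a$ and $b$ attain their extrema on the boundary~\cite[Proposition~2.10]{Che}.

We have $(|X|,|Y|)=(1,p)$ at the corners $(u,v_\pm)$ and $(|X|,|Y|)=(p,1)$ at $(w,v_\pm)$. The product $XY$ branches around $u$ and $w$, and $\theta_{e_0}=\frac\pi2$. Thus its values at $(u,v_+)$ and $(u,v_-)$ are opposite, and likewise at $w$. After changing the sign of $Y$ if needed, the values of $(a,b,k)$ are
\begin{equation}\label{eq:bv}
v_+:(0,0,0),\quad u:(1,p^2,p),\quad w:(p^2,1,p),\quad v_-:(0,0,2p).
\end{equation}
In particular, $a,b\in[0,1]$ everywhere.

\begin{lemma}\label{lem:W}
For $e\ne e_0$, the Wronskian $W_e:=X_{00}Y_{11}-X_{11}Y_{00}$ equals $\pm2\,\partial p/\partial\theta_e$, with a sign that does not depend on $e$.
\end{lemma}
\begin{proof}
Let $Y'$ and $p'$ be computed with $\theta_e+\delta$ in place of $\theta_e$. Consider the 1-form equal to $XY'$ on corners oriented from $x$ to $v$. By \eqref{eq:prop}, its counterclockwise circulation is $\delta W_e+O(\delta^2)$ around the tile of $e$ and zero around the other tiles. Its circulation along the boundary of the disc is $\pm2(p'-p)$.
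\end{proof}

\subsection{Proof of the estimate \eqref{eq:small}}
For $p<\lambda<p^{-1}$, consider the solution $\cX:=\lambda^{1/2}X+i\lambda^{-1/2}Y$ of \eqref{eq:prop}. Up to a sign, its s-embedding and the associated function with increments $|\cX|^2$ are
\[
\cS_\lambda=\lambda a-\lambda^{-1}b+2ik,\qquad Q_\lambda=\lambda a+\lambda^{-1}b.
\]
By~\cite[Section~2.2]{Che}, $\cS_\lambda$ sends the tile of $e$ to a tangential quadrilateral with sides $|\cX_{ij}|^2$ and signed inradius $r_e=W_e\sin\theta_e\cos\theta_e$. Joining the incenter to the vertices cuts it into four triangles of signed areas $\frac12r_e|\cX_{ij}|^2$. Its area is therefore
\begin{equation}\label{eq:area}
|r_e|\,(|\cX_{00}|^2+|\cX_{11}|^2)\ \ge\ 2W_e^2\sin\theta_e\cos\theta_e\ \ge\ c\,(\partial p/\partial J_e)^2.
\end{equation}

By Lemma~\ref{lem:W}, all the triangles are nondegenerate and have the same orientation. By \eqref{eq:bv}, the boundary of the disc is mapped onto that of a convex kite contained in the strip $0\le\operatorname{Im}z\le4p$. The degree argument then shows that the piecewise affine extension of $\cS_\lambda$ is a homeomorphism onto this kite; cf.~\cite{KLRR}.

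The function $Q_\lambda\circ\cS_\lambda^{-1}$ has a continuous extension that is 1-Lipschitz on each triangle~\cite[Section~2.3]{Che}. By convexity it is 1-Lipschitz on the kite. Comparing a vertex $x$ with $v_+$ for $\lambda=1$, we get $(a+b)^2\le(a-b)^2+4k^2$ at $x$, that is,
\begin{equation}\label{eq:ab}
a(x)b(x)\le k(x)^2\le4p^2.
\end{equation}

Given an edge $e$ with an endpoint $x$, choose $\lambda\in2^{\mathbb Z}\cap(p,p^{-1})$ within a factor $2$ of $\min\{p/a(x),1/p\}$. By \eqref{eq:ab}, both $\lambda a(x)$ and $\lambda^{-1}b(x)$ are at most $8p$. At the two corners of the tile incident to $x$ we have $X^2\le a(x)$ and $Y^2\le b(x)$. By \eqref{eq:prop}, the same bounds hold at the other two corners up to a constant factor. Hence the image of this tile under $\cS_\lambda$ lies in the disc $|z|\le Cp$.

Tiles assigned to the same $\lambda$ have disjoint interiors, so their total area is at most $Cp^2$. There are at most $C\log(\mathrm e/p)$ values of $\lambda$. Summing \eqref{eq:area} gives \eqref{eq:small}. \qed

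\begin{remark}
Using only $\lambda=1$ gives $\sum_e\sinh(2J_e)(\partial p/\partial J_e)^2\le2p(1-p^2)$ for all positive couplings. We need the finer estimate because our disorder is not weak.
\end{remark}

\section{Fluctuations of effective couplings}\label{sec:var}

Bounding the variance of a quenched crossing probability by squared influences is an idea used in~\cite{AGMT} for Voronoi percolation. Here an extra difficulty is that a new point may change arbitrarily many edges.

\begin{proposition}\label{prop:var}
Fix $\tau$, $\beta$ and a quad $\cQ$, and let $F:=\min\{\kappa(L\cQ),L^3\}^{1/2}$. As $L\to\infty$, the variance of $F$ stays bounded and $\P[\kappa(L\cQ)>L^3]\to0$.
\end{proposition}

\begin{proof}
By (P4), $\kappa(L\cQ)$ equals $\log\frac{1+p}{1-p}$ or $-\log p$. Here $p=\phi[\mathcal C]$ is the probability of $\mathcal C=\{A\leftrightarrow B\}$ in a quad $(\Omega;A,B)$ of type $\D$ whose arcs are wired separately. Let $\epsilon=\epsilon(\beta)>0$ be a lower bound on the conditional probability of either state of an edge. With probability tending to one, the terminals are disjoint and there are at most $L^{5/2}$ edges. Then $p,1-p\ge\epsilon^{L^{5/2}}$, which proves the second claim.

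Let $\psi(s):=s^{-1}(\log(\mathrm e/s))^{-1/2}$. This function decreases on $(0,1]$, and $\psi(ts)\le t^{-1}\psi(s)$ for $t\le1$. In both cases $|dF/dp|\le C\psi(p(1-p))$. Put $I_e:=\psi(p(1-p))\Cov_\phi(\mathbf 1_{\mathcal C},\omega_e)$, with $I_e:=0$ if $p=1$. Theorem~\ref{thm:infl} gives
\begin{equation}\label{eq:I}
\textstyle\sum_eI_e^2\le C.
\end{equation}
We use the Poincar\'e inequality~\cite[Theorem~18.7]{LP}:
\[
\Var F\le\int\E(D_xF)^2\,dx,\qquad D_xF:=F(\eta\cup\{x\})-F(\eta).
\]

\noindent\textbf{Step 1.} \emph{Good scales around $x$.}
Write $S_R:=x+\Lambda_R$. Let $\gamma,\delta>0$ be small constants. Call a point set \emph{sparse} if it has at most $\gamma R^2$ points in every subset of $S_{8R}$ that has area at most $C_1\delta R^2$ and is a union of squares of the grid $x+\delta^3R\mathbb Z^2$. The constant $C_1$ comes from Lemma~\ref{lem:cover}. Define two events:
\begin{itemize}
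\item $\mathrm{In}_R$: the set $\eta\cap S_R$ is sparse;
\item $\mathrm{Out}_R$: the set $\eta\smallsetminus S_R$ is sparse, and each point of the closure of $S_{7R}\smallsetminus S_{3R}$ is at distance less than $R$ from $\eta$.
\end{itemize}
They depend on $\eta\cap S_R$ and on $\eta\cap(S_{8R}\smallsetminus S_R)$, respectively. The number of unions in the definition depends only on $\delta$. Each of them has more than $\gamma R^2$ points with probability at most $(\mathrm eC_1\delta/\gamma)^{\gamma R^2}$. Thus, for any $\gamma$ we can fix $\delta$ so that
\begin{equation}\label{eq:good}
\P[(\mathrm{In}_R\cap\mathrm{Out}_R)^c]\le C_\gamma e^{-R^2/4},\qquad\inf_{R\ge1}\P[\mathrm{In}_R]>0.
\end{equation}
Let $R_x$ be the smallest $R\in\{1,8,8^2,\dots\}$ for which both events hold.

\smallskip
\noindent\textbf{Step 2.} \emph{Comparing two configurations inside $S_R$.}
Assume that $\mathrm{Out}_R$ holds and that $S_{5R}$ does not meet both $A$ and $B$. The tessellation outside $S_{3R}$ does not depend on $\eta\cap S_R$, and the cells meeting $\partial S_{5R}$ lie in $S_{7R}\smallsetminus S_{3R}$. Let $K:=\Omega\cap S_{5R}$. Let $p^+$ and $p^-$ be the probabilities of $\mathcal C$ given that all edges meeting $K$ are open, respectively closed. They depend only on $\eta\smallsetminus S_R$. So does
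\[
U:=\Delta\cdot\psi(p^+(1-p^-)),\qquad\Delta:=p^+-p^-,
\]
where $U:=0$ if $\Delta=0$.

Let $\Gamma$ be the set of edges that meet $K$ and are incident to a cell meeting $\partial K$. Opening $\Gamma$ merges all these cells, and closing $\Gamma$ cuts off the cells in the interior of $K$. Hence $\phi[\mathcal C\,|\,\Gamma\text{ open}]=p^+$ and $\phi[\mathcal C\,|\,\Gamma\text{ closed}]=p^-$.

Assume also that $\mathrm{In}_R$ holds. By Lemma~\ref{lem:cover} and planarity, $|\Gamma|\le n:=6\gamma R^2+3$ for both $\eta$ and $\eta\cup\{x\}$. In both configurations, therefore, $p$ lies in the interval $[p^-+\epsilon^n\Delta,\,p^+-\epsilon^n\Delta]$. For $q$ in this interval, the ratio of $q(1-q)$ to $p^+(1-p^-)$ lies in $[\epsilon^{2n},1]$. Consequently,
\begin{equation}\label{eq:DU}
|D_xF|\le C\epsilon^{-2n}U.
\end{equation}
The function $\sum_{e\in\Gamma}\omega_e-\mathbf 1_{\Gamma\text{ open}}$ is increasing. So the FKG inequality gives
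\begin{equation}\label{eq:UI}
\textstyle\sum_{e\in\Gamma}I_e\ \ge\ \psi(p(1-p))\,\phi[\Gamma\text{ open}]\,(p^+-p)\ \ge\ \epsilon^{2n}U.
\end{equation}

\noindent\textbf{Step 3.} \emph{Summation.}
If $R_x=R>1$, then the scale $R/8$ is not good. This event depends only on $\eta\cap S_R$, so it is independent of $U$ and of $\mathrm{Out}_R$. By \eqref{eq:good}--\eqref{eq:UI},
\begin{align*}
\E[(D_xF)^2;R_x=R]&\le C\epsilon^{-4n}e^{-R^2/256}\,\E[U^2;\mathrm{Out}_R]\\
&\le C\epsilon^{-4n}e^{-R^2/256}\,\E[U^2;\mathrm{Out}_R\cap\mathrm{In}_R]\\
&\le Cn\epsilon^{-8n}e^{-R^2/256}\,\E\textstyle\sum_{e\subset S_{7R}}I_e^2.
\end{align*}
Integration over $x$ and \eqref{eq:I} give the bound $CR^2n\epsilon^{-8n}e^{-R^2/256}$. This is summable over $R$ once $\gamma$ is small enough.

It remains to treat the pairs $(x,R)$ for which $S_{5R}$ meets both arcs. Then $R\ge c_{\cQ}L$, and $x$ ranges over a set of area $O(R^2)$. Since $|D_xF|\le L^{3/2}$, the total contribution of these pairs tends to zero by \eqref{eq:good}.
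\end{proof}

Thus $\kappa(L\cQ)^{1/2}$ differs from a deterministic number by a tight random variable. This number is the same for congruent quads.

\section{Crossing estimates for the FK-Ising model}\label{sec:RSW}

\subsection{Strategy of the proof}
Let $m(L):=\E\min\{\kappa(LE),L^3\}^{1/2}$, where $E$ is the rectangle of Section~\ref{sub:ann}. The main step is the following alternative.

\begin{proposition}\label{prop:alt}
For all $\tau$ and $\beta$, if $\limsup_{L\to\infty}m(L)=\infty$, then $\liminf_{L\to\infty}m^*(L)=0$.
\end{proposition}

If this fails, we can cut a strip into many corridors, each carrying a large effective coupling. When many corridors pass through the same square, that square is strongly coupled in one direction and weakly in the other. This contradicts Proposition~\ref{prop:var}. Otherwise some corridor is so crooked that it makes $m$ much larger at a smaller scale. The idea of excluding crooked crossings by comparing scales is due to Bollob\'as and Riordan~\cite{BR}.

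\subsection{Proof of Proposition~\ref{prop:alt}}
Suppose that the claim fails. Since $m$ is locally bounded, there is a sequence $L\to\infty$ along which
\[
M:=m(L)^2\to\infty,\qquad m(\ell)\le2m(L)\ \text{ for }1\le\ell\le L,\qquad m^*(L)\ge c>0.
\]
We rescale the plane by $1/L$ and pass to subsequences when needed. The abbreviation w.h.p.\ means `with $\P$-probability tending to one'.

Let $\Omega:=[-7,9]\times[0,1]$, and let $\rho>0$ be a small constant, to be fixed in Step~4. Let $\cF$ be the family of marked squares given by Lemma~\ref{lem:curve}. Let $\cL$ consist of the lines containing their marked sides, together with the lines of the grid $\frac\rho4\mathbb Z^2$ that meet the interior of $\Omega$. Set
\[
N:=8|\cL|+8|\cF|+1\le C\rho^{-2},\qquad h:=1/N,\qquad M_1:=10^{-5}M/N^2.
\]

\noindent\textbf{Step 1.} \emph{Shrinking the arcs.}
Cut each long side of $E$ into $60N$ arcs of length $h/10$. Applying Lemma~\ref{lem:sub} twice gives $\kappa(E)\le4\sum_{A,B}\kappa(E;A,B)$. Since $\kappa(E)\ge M/2$ w.h.p., some fixed pair $A,B$ satisfies $\kappa(E;A,B)\ge3M_1$ with probability bounded below. By Proposition~\ref{prop:var}, $\kappa(E;A,B)\ge2M_1$ w.h.p.

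By the Paley--Zygmund inequality, $\kappa^*(E)$ exceeds a positive constant with probability bounded below. By Lemma~\ref{lem:sub}, the same is true for $\kappa^*(E;A',B')$ for some fixed pair of small arcs. By (P4) and Proposition~\ref{prop:var}, the variable $\kappa((E;A',B')^\perp)$ is then tight.

For $1\le j\le N$, let $(E_j;A_j,B_j)$ be the horizontal translate of $(E;A,B)$ whose bottom arc is centered at $(jh,0)$. For $1\le j<N$, let $(E_j';A_j',B_j')$ be the translate of $(E;A',B')$ whose bottom arc is centered at $(jh+s,0)$. We choose $s\in(0,h)$ so that no primed arc meets an unprimed one; this excludes a set of length at most $2h/5$. All these rectangles lie in $[-6,8]\times[0,1]$.

W.h.p., the following four properties hold, and we fix a realization $\eta$ that has them.
\begin{itemize}
\item[(a)] $\kappa(E_j;A_j,B_j)\ge2M_1$ for all $j$.
\item[(b)] $\sum_j\kappa((E_j';A_j',B_j')^\perp)\le M_1/4$.
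\item[(c)] If $R\in\cF$ and $\kappa(R)\ge M_1$, then $\kappa(R^\perp)\ge M_1/2$.
\item[(d)] If $\Sigma$ is the strip between two consecutive grid lines $\ell,\ell'\in\cL$, then $\kappa(\Sigma\cap\Omega;\ell,\ell')\le C_2M/\rho$, where $C_2$ is an absolute constant.
\end{itemize}
Property (c) follows from Proposition~\ref{prop:var}, because $R$ and $R^\perp$ are congruent. For (d), cover $\ell\cap\Omega$ by $O(1/\rho)$ squares $x+\Lambda_r$ with $x\in\ell$ and $r=\rho/20$. By Lemma~\ref{lem:sub}, (P1) and (P2), the coupling in question is at most $2\sum_x\alpha(x,r)$. Now use \eqref{eq:ann}. Since $m(rL)\le2m(L)$, each copy of $rE$ has $\kappa\le5M$ w.h.p.

\smallskip
\noindent\textbf{Step 2.} \emph{Corridors.}
Let $\phi$ be the FK measure on $G_\Omega$ with each of the arcs $A_j,B_j$ wired separately. Let $O_j$ be the event that an open curve joins $A_j$ to $B_j$ in $E_j$. Let $O'$ be the event that, for every $j$, a dual-open curve joins $A_j'$ to $B_j'$ in $E_j'$. By (P3), (P2) and the FKG inequality,
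\[
\phi[O_j^c]\le2e^{-2M_1},\qquad\phi[O']\ge e^{-M_1/4}.
\]
Explore the open clusters of the arcs $A_j$ with $j$ odd, and denote the resulting information by $\mathcal H$. Let $\mathcal A$ be the event that $O'$ and all $O_j$ occur and that
\begin{equation}\label{eq:cond}
\phi[O_j^c\,|\,\mathcal H]\le e^{-M_1}\quad\text{for all even }j.
\end{equation}
By the Markov inequality,
\begin{equation}\label{eq:lower}
\phi[\mathcal A]\ge e^{-M_1/4}-4Ne^{-M_1}.
\end{equation}

From now on assume that $\mathcal A$ occurs. The arcs $A_j$ then belong to distinct clusters. For odd $j$, use $\mathcal H$ to choose a simple polygonal open curve $\gamma_j\subset E_j$ in the cluster of $A_j$ that joins the bottom and the top of $\Omega$ and meets them only at its ends. For even $j$, the \emph{corridor} $U_j$ is the Jordan domain between $\gamma_{j-1}$ and $\gamma_{j+1}$.

Discard the corridors whose bottom or top side meets a line of $\cL$. At most $4|\cL|$ are discarded, so at least $4|\cF|$ remain.

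\smallskip
\noindent\textbf{Step 3.} \emph{Tubes.}
In each remaining corridor $U=U_j$, choose a simple generic polygonal curve $\zeta$ from the bottom to the top that has the least number of intersections with the lines of $\cL$. This curve need not be open.

A \emph{cross-cut} is a component of $\ell\cap U$ with $\ell\in\cL$. The curve $\zeta$ meets each cross-cut at most once. Otherwise we could shortcut along the cross-cut. This reduces the number of intersections with $\ell$, and a segment meets another line only if every curve with the same ends does.

Let $\Sigma$ be the open strip between two parallel lines $\ell,\ell'\in\cL$. A \emph{tube} is a component $T$ of $U\cap\Sigma$ that $\zeta$ crosses from one of these lines to the other. Since $U$ is simply connected, the components of $U\smallsetminus(\ell\cup\ell')$ form a tree whose edges are cross-cuts. The bottom side of $U$ borders a single component, and so does the top side. The curve $\zeta$ follows the simple path between these two in the tree. It follows that:
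\begin{itemize}
\item different crossings of $\Sigma$ by $\zeta$ lie in different tubes;
\item tubes do not touch $\partial\Omega$;
\item every curve in $U$ from the bottom to the top crosses every tube between $\ell$ and $\ell'$.
\end{itemize}

Let $\kappa(T)$ be the effective coupling between $\ell$ and $\ell'$ of the unexplored part of $G_{\overline\Sigma\cap\Omega}$ lying in $T$. Given $\mathcal H$, the event $O_j$ requires an open crossing of this graph. By (P2) and \eqref{eq:cond},
\begin{equation}\label{eq:tube}
\kappa(T)\ge M_1\quad\text{for every tube }T.
\end{equation}

\noindent\textbf{Step 4.} \emph{No corridor is crooked.}
Suppose that $\zeta$ has at least $\rho^{-7}$ non-overlapping subcurves of diameter at least $\rho$. Each of them crosses a strip between consecutive grid lines, and there are $O(1/\rho)$ such strips. So one strip $\Sigma$ contains at least $c\rho^{-6}$ tubes. Their graphs meet only at the terminals. By (P1) and \eqref{eq:tube},
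\[
\kappa(\Sigma\cap\Omega;\ell,\ell')\ge c\rho^{-6}M_1\ge c'\rho^{-2}M,
\]
with an absolute constant $c'>0$. We fix $\rho$ so small that this contradicts (d). By Lemma~\ref{lem:curve}, each curve $\zeta$ therefore crosses some square of $\cF$ between its marked sides.

\smallskip
\noindent\textbf{Step 5.} \emph{Conclusion.}
Some square $R\in\cF$ is crossed by the curves of four different corridors. These four crossings are disjoint. Let $T,T'$ be the tubes containing the two middle ones. They cannot meet the two outer crossings, so $T,T'\subset R$. Thus $\kappa(R)\ge M_1$ by (P1) and \eqref{eq:tube}.

Moreover, $T$ and $T'$ are crossed by open curves belonging to different clusters. We have shown that on $\mathcal A$ the event of Lemma~\ref{lem:two} occurs for some $R\in\cF$ with $\kappa(R)\ge M_1$. By (c),
\[
\phi[\mathcal A]\le2|\cF|\,e^{-M_1/2}.
\]
Since $M_1\to\infty$ while $N$ and $\cF$ are fixed, this contradicts \eqref{eq:lower}. \qed

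\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:RSW}}\mbox{}

\noindent\textbf{Step 1.} \emph{A finite-size criterion.}
Tile the plane by translates of $\Lambda_r$. An open curve of diameter $Cnr$ visits a self-avoiding $*$-path of $n$ of these squares and crosses the annuli around them. At least $n/100$ of these annuli are separated as in Section~\ref{sub:ann}. So there is an absolute constant $\delta_0>0$ such that the condition
\begin{equation}\label{eq:crit}
\E\xi(0,r)<\delta_0\quad\text{for some }r
\end{equation}
implies the exponential bound in Theorem~\ref{thm:main}(i). In that case, almost surely large squares are not surrounded by open circuits. Hence the dual model percolates and has positive magnetization.

The function $\E\xi(0,r)$ is continuous and increasing in $\beta$. As $\beta\to0$, it tends to the probability that the annulus is not regular. Thus \eqref{eq:crit} holds exactly for $\beta<\beta_1$, for some $\beta_1>0$. Similarly, it holds for the dual model exactly for $\beta>\beta_2$, for some $\beta_2<\infty$. The two regimes exclude each other, so $\beta_1\le\beta_2$. This proves (i) for $\beta<\beta_1$ and (iii) for $\beta>\beta_2$.

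\smallskip
\noindent\textbf{Step 2.} \emph{Crossing estimates for $\beta\in[\beta_1,\beta_2]$.}
By \eqref{eq:ann}, $\liminf m=0$ would imply \eqref{eq:crit}. Hence $\liminf m>0$, and likewise $\liminf m^*>0$. Proposition~\ref{prop:alt}, applied to both models, shows that $m$ and $m^*$ are bounded. By \eqref{eq:ann} again, $\alpha(0,L)$ and $\alpha^*(0,L)$ are tight as $L\to\infty$.

An annulus that is not crossed by an open curve contains a dual-open circuit, and vice versa. So (P2) gives the conclusion of Theorem~\ref{thm:RSW}. Also $\E\xi(0,r)\le1-c$ for all large $r$. Multiplying over $r=10^i$ gives the bound in (ii).

\smallskip
\noindent\textbf{Step 3.} \emph{The equality $\beta_1=\beta_2$.}
Suppose that $\beta_1<\beta_2$. Let $\phi_\beta$ be the free FK measure on the edges meeting $\Lambda_{4L}$. Let $\mathcal C$ be the event that $\Lambda_{3L}\smallsetminus\Lambda_L$ contains an open circuit around $\Lambda_L$. Such a circuit meets $[L,3L]\times\{0\}$, so it crosses one of a bounded number of annuli of inner radius $L/4$. By Step~2 and the FKG inequality, there is $c_0>0$ such that, for large $L$, with $\P$-probability at least $3/4$,
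\begin{equation}\label{eq:nondeg}
c_0\le\phi_{\beta_1}[\mathcal C]\le\phi_{\beta_2}[\mathcal C]\le1-c_0.
\end{equation}

Let $\iota_\beta:=\max_e(\phi_\beta[\mathcal C\,|\,e\text{ open}]-\phi_\beta[\mathcal C\,|\,e\text{ closed}])$. Couple these two conditional measures monotonically by exploring the cluster of $e$ in the larger configuration, so that they agree away from this cluster. The difference is then at most the probability, given that $e$ is open, that this cluster has diameter at least $2L$.

Fix $k$ and put $r_i:=10^{-i}L$. W.h.p.\ every edge lies in a square $x+\Lambda_{r_k}$, where $x$ ranges over a fixed set of $O(100^k)$ points. Therefore, for all $\beta\le\beta_2$,
\[
\iota_\beta\le\max_x\textstyle\prod_{i=1}^k\xi_{\beta_2}(x,r_i).
\]
By Step~2 there is $c_1>0$ such that $\P[\xi_{\beta_2}(0,r)>1-c_1]\le10^{-6}$ for large $r$. The factors are independent. So the probability that, for some $x$, at least half of them exceed $1-c_1$ is $O(100^k\,2^k\,10^{-3k})$. Consequently, for large $k$ and then large $L$, there is a realization satisfying both \eqref{eq:nondeg} and $\iota_\beta\le(1-c_1)^{k/2}$.

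The inequality of Graham and Grimmett~\cite{GG} states that, for increasing events and $\beta\in[\beta_1,\beta_2]$,
\[
\tfrac{d}{d\beta}\phi_\beta[\mathcal C]\ \ge\ c\,\phi_\beta[\mathcal C](1-\phi_\beta[\mathcal C])\log\frac1{2\iota_\beta},
\]
where $c>0$ depends only on $\beta_1,\beta_2$. For large $k$ this contradicts \eqref{eq:nondeg}.

We conclude that $\beta_1=\beta_2=:\beta_c^\tau$. By definition, $\beta_2$ is dual to the value $\beta_1$ of the other graph, which gives the relation between $\beta_c^\D$ and $\beta_c^\V$. \qed

\appendix
\section{Two geometric lemmas}

The first lemma uses the link between step counts and H\"older parametrizations of curves; cf.~\cite{AB}.

\begin{lemma}\label{lem:curve}
For all small $\rho$ there is a family $\cF$ of at most $C\rho^{-2}$ squares inside $(-7,9)\times(0,1)$, each with a marked pair of opposite sides, with the following property. Every curve joining the bottom and the top of $[-6,8]\times[0,1]$ either crosses a square of $\cF$ between its marked sides, or has at least $\rho^{-7}$ non-overlapping subcurves of diameter at least $\rho$.
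\end{lemma}
\begin{proof}
The \emph{extent} of a curve in a direction is the length of its projection. Every nonconstant curve has a subcurve whose extents in two perpendicular directions differ. Indeed, take a shortest parameter interval on which the curve has full diameter $d$. Only its two ends are at distance $d$, so the extent perpendicular to the segment joining them is less than $d$.

Consider a piece $\gamma$ of the given curve that starts at height $\frac12$ and stops at distance $\frac1{10}$ from its starting point. Let $z_0$ be that point, and let $z_{i+1}$ be the first point after $z_i$ at distance $\rho$ from it. This defines $z_0,\dots,z_n$. If $n\ge\rho^{-7}$, we are done.

We claim that there is $\varepsilon_0>0$ such that, if $\rho$ is small and $n<\rho^{-7}$, then some subcurve of $\gamma$ has perpendicular extents $w\ge\rho$ and $w'\le(1-\varepsilon_0)w$. Choose $i<j$ maximizing $|z_j-z_i|/(j-i)^{1/14}$. The maximum is at least $\rho^{1/2}/20$, and hence so is $d:=|z_j-z_i|$. Rescale the part of $\gamma$ between $z_i$ and $z_j$ by $1/d$, and parametrize it by $[0,1]$ with the points $z_l$ equally spaced. At these points it is $\frac1{14}$-H\"older with constant one. Between consecutive points it oscillates by $O(\rho/d)=O(\rho^{1/2})$.

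If the claim failed along a sequence with $\rho,\varepsilon_0\to0$, translates of these curves would have a uniform subsequential limit whose ends are at distance one. The first paragraph, applied to this limit, gives a contradiction.

A subcurve as in the claim crosses the square of side $(1-\varepsilon_0/2)w$ that has the same center and axes as its bounding rectangle. This remains true if the side and the center change by at most $\varepsilon_0w/100$ and the angle by at most $\varepsilon_0/100$. Nets for these parameters, with $\rho\le w\le\frac15$, give $O(\rho^{-2})$ squares.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $0<\delta<\frac1{10}$, and let $K\subset\Lambda_{5R}$ be convex. Consider the Voronoi cells of a locally finite set whose nuclei lie in $\Lambda_{6R}$. Among them, take those that meet $\partial K$ and their neighbors. The nuclei of these cells are covered by squares of the grid $\delta^3R\mathbb Z^2$ of total area at most $C_1\delta R^2$, where $C_1$ is an absolute constant.
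\end{lemma}
\begin{proof}
Call a nucleus $z\in\Lambda_{6R}$ \emph{$r$-large} if its cell contains a point $y_z$ with $|y_z-z|=r$. The open disc $B(y_z,r)$ then contains no nuclei. We first show that, for $s<r\le R$, the $r$-large nuclei are covered by $CR^2/(rs)$ discs of radius $s$.

Let $Z$ be a maximal $s$-separated set of them, and let $V_t:=\bigcup_{z\in Z}B(y_z,t)$. Contracting each Voronoi cell of the set $\{y_z\}$ towards its nucleus shows that $|V_{r-s}|\ge(1-s/r)^2|V_r|$. Hence $|V_r\smallsetminus V_{r-s}|\le CR^2s/r$. For $z\in Z$, take the disc of radius $s/8$ centered at distance $s/4$ from $z$ towards $y_z$. These discs are disjoint and lie in $V_r\smallsetminus V_{r-s}$. Thus $|Z|\le CR^2/(rs)$.

The nucleus of a cell meeting $\partial K$ either lies within $\delta R$ of $\partial K$ or is $\delta R$-large. The nucleus of a neighboring cell either lies within $2\delta^2R$ of it or is $\delta^2R$-large. Apply the covering bound with $(r,s)=(\delta R,\delta^2R)$, tripling the radii, and with $(r,s)=(\delta^2R,\delta^3R)$. Together with the $2\delta R$-neighborhood of $\partial K$, the resulting discs cover all the nuclei in question. They meet grid squares of total area $O(\delta R^2)$.
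\end{proof}

\begin{thebibliography}{99}
\bibitem{AGMT} D.~Ahlberg, S.~Griffiths, R.~Morris, V.~Tassion. Quenched Voronoi percolation. \emph{Adv. Math.} 286 (2016).
\bibitem{AB} M.~Aizenman, A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
\bibitem{ADS} M.~Aizenman, H.~Duminil-Copin, V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{BV} H.~Barghathi, T.~Vojta. Phase transitions on random lattices: how random is topological disorder? \emph{Phys. Rev. Lett.} 113 (2014).
\bibitem{BR} B.~Bollob\'as, O.~Riordan. The critical probability for random Voronoi percolation in the plane is 1/2. \emph{Probab. Theory Related Fields} 136 (2006).
\bibitem{Che} D.~Chelkak. Ising model and s-embeddings of planar graphs. arXiv:2006.14559.
\bibitem{CW} D.~Chelkak, Y.~Wei. Strong RSW estimates for the FK-Ising model on s-embeddings. arXiv:2610.11990.
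\bibitem{CFL} N.~H.~Christ, R.~Friedberg, T.~D.~Lee. Random lattice field theory: general formulation. \emph{Nuclear Phys. B} 202 (1982).
\bibitem{DSS} J.~Ding, J.~Song, R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).
\bibitem{DT} H.~Duminil-Copin, V.~Tassion. Renormalization of crossing probabilities in the planar random-cluster model. \emph{Mosc. Math. J.} 20 (2020).
\bibitem{EGRW} D.~Espriu, M.~Gross, P.~E.~L.~Rakow, J.~F.~Wheater. Random lattice: Ising model and fermions. \emph{Nuclear Phys. B} 265 (1986).
\bibitem{GG} B.~Graham, G.~Grimmett. Sharp thresholds for the random-cluster and Ising models. \emph{Ann. Appl. Probab.} 21 (2011).
\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model.} Springer, 2006.
\bibitem{JKV} W.~Janke, M.~Katoot, R.~Villanova. Single-cluster Monte Carlo study of the Ising model on two-dimensional random lattices. \emph{Phys. Rev. B} 49 (1994).
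\bibitem{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, M.~Russkikh. Dimers and circle patterns. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{KT} L.~K\"ohler-Schindler, V.~Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172 (2023).
\bibitem{LP} G.~Last, M.~Penrose. \emph{Lectures on the Poisson Process.} Cambridge University Press, 2017.
\bibitem{Lis} M.~Lis. Circle patterns and critical Ising models. \emph{Comm. Math. Phys.} 370 (2019).
\bibitem{Mah} R.~Mahfouf. Crossing estimates for the Ising model on general s-embeddings. \emph{Proc. Lond. Math. Soc.} (2025).
\bibitem{Mah2} R.~Mahfouf. The near-critical random-bond Ising model via embedding deformation. Preprint, 2025.
\bibitem{OAI} OpenAI. Quenched $\mathrm{SLE}_3$ universality for the weak random-bond Ising model. Preprint, github.com/openai/math, 2026.
\end{thebibliography}
\end{document}
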